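\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,mathtools,mathrsfs,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\numberwithin{equation}{section}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\HH}{\mathcal H}
\newcommand{\mm}{\mathfrak m}
\newcommand{\R}{\mathbb R}
\newcommand{\tU}{\widetilde U}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Local fundamental groups under a lower Ricci bound]{On the local fundamental groups of spaces with Ricci curvature bounded below}
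\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Remove an $F_\sigma$ set of zero $(n-2)$-dimensional measure from a non-collapsed $\RCD(K,n)$ space. We show that the local fundamental groups of the complement are finite, of order at most the inverse of the volume density. No upper curvature bound and no smoothness are assumed. The bound and the size condition are both sharp. This gives the extension to lower Ricci bounds predicted by Sun, Wang and Zhang, and proves their conjecture on polarized K\"ahler limits.
\end{abstract}

\maketitle

\section{Introduction}

Gromov--Hausdorff limits of manifolds with a uniform lower Ricci bound, and more generally $\RCD(K,N)$ spaces, are semi-locally simply connected \cite{PW,Wang}. Small loops can become essential once singular points are removed, as happens for a quotient singularity. For non-collapsed limits with a \emph{two-sided} Ricci bound, Sun--Wang--Zhang \cite[Theorem 1.1]{SWZ} proved that the local first homology group of the regular set has uniformly bounded exponent. They conjectured that the local fundamental group is finite, of order at most the inverse of the volume density. They also predicted that the upper Ricci bound can be dropped if the singular points of codimension two are added to the regular set.

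In this paper we prove these statements under a synthetic lower Ricci bound alone. We first fix some notation. For $n\ge2$ and $v\in(0,1]$, let $\mathcal N(n,v)$ be the class of pointed spaces $(X,d,p)$ such that $(X,d,\HH^n)$ is an $\RCD(-(n-1),n)$ space and
\begin{equation}\label{eq:nc}
\HH^n(B_r(p))\ge v\,\omega_nr^n\qquad\text{for all } r\in(0,1].
\end{equation}
Here $\omega_n$ is the volume of the Euclidean unit ball. The class contains all limits of complete $n$-manifolds satisfying $\Ric\ge-(n-1)$ and \eqref{eq:nc}. The \emph{volume density} $\theta(x)=\lim_{r\to0}\HH^n(B_r(x))/(\omega_nr^n)$ lies in $(0,1]$ for every $x\in X$ \cite{DPG}.

Our main result is the following.

\begin{theorem}[Sharp order bound for local fundamental groups]\label{thm:main}
Given $n\ge2$ and $v\in(0,1]$, there is $t=t(n,v)>0$ with the following property. Let $(X,d,p)\in\mathcal N(n,v)$, and let $S\subset X$ be a countable union of closed sets with $\HH^{n-2}(S)=0$. Then
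\[
\bigl|\im\bigl(\pi_1(B_t(p)\setminus S)\to\pi_1(B_1(p)\setminus S)\bigr)\bigr|\le\frac1v .
\]
If the bound is relaxed to $2/v$, one can take $t=c(n)v$.
\end{theorem}

The sets $B_r(p)\setminus S$ are path connected (Lemma \ref{lem:paths}), so we omit base points. Equality holds when $X=\R^n/G$ and $S=\{p\}$ is the vertex, where $n\ge3$ and $G\subset O(n)$ is a finite group acting freely on the sphere. The condition $\HH^{n-2}(S)=0$ cannot be weakened to smallness of $\HH^{n-2}(S)$, since a tiny round $(n-2)$-sphere in $\R^n$ produces the group $\mathbb Z$.

Let $\mathcal R\subset X$ be the regular set, and let $\mathcal R^+\supset\mathcal R$ be the set of points at which some tangent cone splits off $\R^{n-2}$. Thus $\mathcal R^+$ is the complement of the stratum $\mathcal S^{n-3}$. This stratum need not be closed under a lower Ricci bound, which is why we allow $F_\sigma$ sets.

\begin{corollary}\label{cor:reg}
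For $(X,d,p)\in\mathcal N(n,v)$ and $t\le t(n,v)$, the group
\[
\im\bigl(\pi_1(B_t(p)\cap\mathcal R^+)\to\pi_1(B_1(p)\cap\mathcal R^+)\bigr)
\]
has order at most $1/v$. For all sufficiently small $t$ it is independent of $t$ and has order at most $1/\theta(p)$.
\end{corollary}

For limits with a two-sided Ricci bound one has $\mathcal R^+=\mathcal R$ by \cite{CN}. So Theorem 1.1 and Conjecture 1 of \cite{SWZ} are special cases.

We deduce Theorem \ref{thm:main} from a result on covering spaces, which needs no non-collapsing assumption. Call a subset $S$ of a metric measure space $(X,d,\mm)$ \emph{thin} if, for every $\delta>0$, it is covered by countably many balls $B_{r_i}(x_i)$ with
\[
r_i\le\delta,\qquad\sum_ir_i^{-2}\,\mm(B_{r_i}(x_i))\le\delta .
\]
In a non-collapsed space, sets with $\HH^{n-2}(S)=0$ are thin by volume comparison.

\begin{theorem}\label{thm:cover}
Let $(X,d,\mm)$ be an $\RCD(K,N)$ space with $2\le N<\infty$, and let $S\subset X$ be closed and thin. Let $\pi:\tU\to X\setminus S$ be a connected covering, of finite or infinite degree, with the lifted length metric and measure. Let $Y$ be the metric completion of $\tU$, with the measure extended by zero. Then $Y$ is an $\RCD(K,N)$ space.
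\end{theorem}

We give three applications. First, let $\mathcal P(n,v)$ be the class of pointed limits of complete polarized K\"ahler manifolds of complex dimension $n$ which satisfy $\Ric\ge-1$ and \eqref{eq:nc} in real dimension $2n$. Every $Z\in\mathcal P(n,v)$ is a normal complex space \cite{DS,LS}. Write $\mathscr R$ for its complex analytic regular part. As in \cite{SWZ}, the Ricci form of $Z$ is \emph{locally $\partial\bar\partial$-exact} if near every point of $Z$ we have $\Ric=\sqrt{-1}\partial\bar\partial\varphi$ on $\mathscr R$, with $\varphi$ the sum of a plurisubharmonic function and a bounded function.

\begin{corollary}\label{cor:kahler}
Let $(Z,d,p)\in\mathcal P(n,v)$ and $t=t(2n,v)$.
\begin{enumerate}
\item The group $\im(\pi_1(B_t(p)\cap\mathscr R)\to\pi_1(B_1(p)\cap\mathscr R))$ has order at most $1/v$.
\item If the Ricci form of $Z$ is locally $\partial\bar\partial$-exact, then $Z$ has log terminal singularities.
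\end{enumerate}
\end{corollary}

Part (1) proves \cite[Conjecture 2]{SWZ}. The converse of (2) is shown in \cite[Section 5]{SWZ}, so \cite[Question 1]{SWZ} has a positive answer.

Second, we obtain a sharp form of \cite[Corollary 1.5]{SWZ}.

\begin{corollary}\label{cor:global}
Let $(X,d,\HH^n)$ be an $\RCD(n-1,n)$ space, $n\ge2$, and let $S$ be an $F_\sigma$ set with $\HH^{n-2}(S)=0$. Then $|\pi_1(X\setminus S)|\le\HH^n(\mathbb S^n)/\HH^n(X)$.
\end{corollary}

Third, when the volume bound is dropped as well, finiteness is replaced by a Margulis lemma.

\begin{corollary}\label{cor:margulis}
For $2\le N<\infty$ there is $t=t(N)>0$ such that, for every $\RCD(-(N-1),N)$ space $X$, every $p\in X$ and every closed thin set $S$, the group $\im(\pi_1(B_t(p)\setminus S)\to\pi_1(B_1(p)\setminus S))$ is virtually nilpotent.
\end{corollary}

For $S=\emptyset$, Theorem \ref{thm:cover} is due to Mondino--Wei \cite{MW}. For log terminal singularities, finiteness of the local fundamental group of the regular part is a theorem of Braun \cite{Braun}, and Xu--Zhuang \cite{XZ} bound its order in terms of the normalized volume. Fu--Guo--Song--Wang \cite{FGSW} prove that the completed universal cover of the regular part of a projective Calabi--Yau variety is an $\RCD$ space; see also \cite{FS}. Braun's theorem is an input in \cite{FGSW}, whereas here local finiteness is a conclusion. Criteria for extending a lower Ricci bound from a smooth part were given by Honda--Sun \cite{HS}, and by Antonelli--Sz\'ekelyhidi \cite{AS} for $L^\infty$ metrics with singular set of codimension greater than $3-\frac1{n-1}$.

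The main step of our proof is an $L^2$ estimate for the Hessian of a function $u$ on $\tU$ with $\Delta u\in L^2$. Cutting off Bochner's inequality near $S$ by a function $\eta$ produces an error $\int\Hess\eta(\nabla u,\nabla u)$. Thinness makes $\Hess\eta$ small only in $L^1(X)$, so there are two difficulties: $\nabla u$ may be unbounded, and the error must be summed over infinitely many sheets. For the first, we approximate the Laplace equation by equations of minimal surface type, whose flux is essentially bounded, and apply Bochner's inequality to the flux. Estimating derivatives of the flux is an idea we take from Cianchi--Maz'ya \cite{CiMa}; for $\RCD$ spaces see \cite{BV,SV}. For the second, we attach independent random signs to the sheets and solve the nonlinear equation on the resulting bundle, whose fibres have mass one. Theorem \ref{thm:main} for closed $S$ then follows from a localization and Anderson's counting argument \cite{And}. Because the bound is uniform in $S$, we can pass to $F_\sigma$ sets.

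Section \ref{sec:prelim} collects the analytic background. Theorems \ref{thm:cover} and \ref{thm:main} are proved in Section \ref{sec:proof}, and the corollaries in Section \ref{sec:app}. Section \ref{sec:disc} records two remaining questions.

\section{Preliminaries}\label{sec:prelim}

Throughout, $(X,d,\mm)$ is an $\RCD(K,N)$ space with full support, $2\le N<\infty$, and $\kappa=\max\{-K,0\}$. Such a space is proper and geodesic, and satisfies the Bishop--Gromov inequality. We write $\|\cdot\|$ for $L^2$ norms.

\begin{theorem}[\cite{EKS,AMS,CaMi,Li}]\label{thm:char}
A complete separable length space with a Borel measure $\mm$ of full support is $\RCD(K,N)$ if and only if the following hold.
\begin{enumerate}
\item[(a)] $\mm(B_r(o))\le Ce^{Cr^2}$ for some point $o$, some $C$ and all $r$.
\item[(b)] $W^{1,2}$ is a Hilbert space.
\item[(c)] Every $u\in W^{1,2}$ with $|\nabla u|\le1$ has a $1$-Lipschitz representative.
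\item[(d)] For $u,\phi\in D(\Delta)$ with $\Delta u\in W^{1,2}$, $\phi\ge0$ and $\phi,\Delta\phi\in L^\infty$,
\[
\frac12\int|\nabla u|^2\Delta\phi\ge\int\phi\Bigl(\frac{(\Delta u)^2}N+\la\nabla u,\nabla\Delta u\ra+K|\nabla u|^2\Bigr).
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{Wang}]\label{thm:wang}
For every $x\in X$ and $R>0$ there is $r>0$ such that every loop in $B_r(x)$ is contractible in $B_R(x)$.
\end{theorem}

In particular, connected open subsets of $X$ have simply connected covers. Also, a loop in an open set is homotopic in that set to every loop sufficiently close to it.

We use three standard local facts. A function with $|\nabla u|\le L$ on an open set is locally $L$-Lipschitz there. Bounds for $|u|$ and $|\Delta u|$ on an open set give bounds for $|\nabla u|$ on compact subsets \cite{Jiang}. By the weak Harnack inequality, a continuous $u\ge0$ with $\Delta u\le Cu$ on a connected open set is positive or identically zero.

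A \emph{cutoff function} will mean a compactly supported Lipschitz function $X\to[0,1]$ with bounded Laplacian. By \cite[Lemma 3.1]{MN}, for $x\in X$ and $r\le1$ there is a cutoff function with
\begin{equation}\label{eq:MN}
\chi=1\text{ on }B_r(x),\qquad\supp\chi\subset B_{2r}(x),\qquad r|\nabla\chi|+r^2|\Delta\chi|\le C(K,N).
\end{equation}
These give partitions of unity by cutoff functions. Fix $o\in X$. Summing such functions over a $1$-net of $B_R(o)$ and truncating smoothly, we get cutoff functions $\chi_R$ with
\begin{equation}\label{eq:chiR}
\chi_R=1\text{ on }B_R(o),\qquad\supp\chi_R\subset B_{R+2}(o),\qquad|\nabla\chi_R|+|\Delta\chi_R|\le C(K,N).
\end{equation}

We use the second order calculus of \cite[Chapter 3]{Gigli}; see also \cite{Sav}. Every $w\in D(\Delta)$ has a Hessian, the Leibniz and chain rules hold, $|\nabla|\nabla w||\le|\Hess w|$, and
\begin{equation}\label{eq:CZ}
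\|\Hess w\|^2\le\|\Delta w\|^2+\kappa\|\nabla w\|^2 .
\end{equation}
The covariant derivative of vector fields is a closed operator on $L^2$. The \emph{test functions}, meaning bounded Lipschitz $w\in D(\Delta)$ with $\Delta w\in W^{1,2}$, are dense in $D(\Delta)$ for the graph norm. Put
\[
E_w=\Delta w\,\nabla w-\Hess w(\nabla w).
\]
For a test function $w$ and a bounded $\phi\ge0$ with $|\nabla\phi|\in L^2$, Bochner's inequality reads
\begin{equation}\label{eq:B}
\int\phi\bigl(|\Hess w|^2+K|\nabla w|^2\bigr)\le\int\phi(\Delta w)^2+\la E_w,\nabla\phi\ra .
\end{equation}
It also holds with $(\Delta w)^2/N$ in place of $|\Hess w|^2$.

For an open set $B$, let $D_\loc(\Delta,B)$ be the set of $w\in W^{1,2}_\loc(B)$ with $\Delta w\in L^2_\loc(B)$. For such $w$ and a cutoff function $\chi$ supported in $B$ we have $\chi w\in D(\Delta)$. So \eqref{eq:CZ} gives interior $L^2$ estimates for $\Hess w$.

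We only apply \eqref{eq:B} with $\phi=\eta\,\beta(|\nabla w|)$, where $\beta\ge0$ is smooth and even, and $\beta(s)$ and $s\beta'(s)$ are bounded. Writing $\nu=\nabla w/|\nabla w|$, we have
\[
\la E_w,\nabla\beta(|\nabla w|)\ra=|\nabla w|\beta'(|\nabla w|)\bigl(\Delta w\Hess w(\nu,\nu)-|\Hess w(\nu)|^2\bigr).
\]
This is a quadratic form in $(\Delta w,\Hess w)$ whose coefficients are bounded continuous functions of $\nabla w$. Hence all terms of \eqref{eq:B} are continuous in the graph norm. It follows that both versions of \eqref{eq:B} hold for $w\in D(\Delta)$ with $\eta=1$, and for $w\in D_\loc(\Delta,B)$ with $0\le\eta\in\Lip_c(B)$.

\begin{lemma}\label{lem:cutoff}
Let $S$ be closed and thin, $U=X\setminus S$, and let $\chi$ be a cutoff function. There are cutoff functions $\zeta_k$ supported in $U$ such that
\[
\zeta_k\to\chi\text{ in }W^{1,2},\qquad\Hess(\zeta_k^2)\to\Hess(\chi^2)\text{ in }L^1,
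\]
and $\zeta_k=\chi$ on any given compact subset of $U$ for large $k$.
\end{lemma}

\begin{proof}
Cover $S\cap\supp\chi$ by finitely many balls which meet it and are as in the definition of thinness, with $\delta=1/k$. Let $h$ be the sum of the corresponding functions \eqref{eq:MN}. Applying \eqref{eq:CZ}, the Cauchy--Schwarz inequality and volume doubling to each summand gives
\[
\int h+|\Delta h|+|\Hess h|\le C\delta .
\]
Moreover $\int_{\{h<1\}}|\nabla h|^2=-\int\min\{h,1\}\Delta h\le C\delta$. Fix a smooth $\Phi:\R\to[0,1]$ with $\Phi(0)=0$ and $\Phi=1$ on $[1,\infty)$. Then $\xi=\Phi(h)$ equals $1$ near $S\cap\supp\chi$, is supported within distance $3\delta$ of $S$, and satisfies $\int\xi+|\nabla\xi|^2+|\Hess\xi|\le C\delta$. By the Leibniz rule, $\zeta_k=\chi(1-\xi)$ has the stated properties.
\end{proof}

\begin{lemma}\label{lem:paths}
If $S$ is closed and thin, every path $\gamma$ with endpoints outside $S$ is a uniform limit of paths $\gamma_k$ in $X\setminus S$ with the same endpoints and with $\limsup_k\operatorname{length}(\gamma_k)\le\operatorname{length}(\gamma)$. If $S$ is a thin $F_\sigma$ set and $O$ is open and connected, then $O\setminus S$ is path connected.
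\end{lemma}

\begin{proof}
Thin sets have measure zero, so their complements are dense. Suppose $S$ is closed, and let $d_U\le\infty$ be the length metric of $U=X\setminus S$. For $x\in U$ the function $g=(R-d_U(x,\cdot))_+$ is locally $1$-Lipschitz on $U$. Apply Lemma \ref{lem:cutoff} with $\chi=1$ on $B_R(x)$. Then $\zeta_kg\to g$ in $W^{1,2}(X)$ and $|\nabla g|\le1$. By Theorem \ref{thm:char}(c), $g$ is $1$-Lipschitz on $U$ for $d$. Since $R$ is arbitrary, $d_U=d$. Now subdivide $\gamma$ finely, move the interior vertices slightly into $U$, and join them by almost minimizing paths in $U$.

For the second statement, write $S=\bigcup_jS_j$ with $S_j$ closed, and fix $x,y\in O\setminus S$. In the complete metric space of paths from $x$ to $y$, those avoiding $S_j$ form an open dense set. Those contained in $O$ form a non-empty open set. Baire's theorem gives a path in $O\setminus S$.
\end{proof}

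The next lemma turns a ball into a complete space, at an arbitrarily small cost in dimension.

\begin{lemma}\label{lem:local}
Suppose $K=-(N-1)$ and let $p\in X$. There are a connected open set $O$ with $B_{1/4}(p)\subset O\subset B_{1/2}(p)$, a complete length metric $d'$ on $O$ and a measure $\mm'$ on $O$ such that:
\begin{enumerate}
\item $d'$ and $\mm'$ are locally comparable to $d$ and $\mm$, and within $B_{1/4}(p)$ they give the same lengths and volumes as $d$ and $\mm$;
\item $(O,d',\mm')$ is an $\RCD(-C(N)/\delta,N+\delta)$ space for every $\delta\in(0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the time change theorem of Han--Sturm \cite{HaSt}, in the following case. Let $h$ be a bounded Lipschitz function with bounded Laplacian. Multiply the length element by $e^h$ and the measure by $e^{2h}$. The new space is $\RCD(K',N')$ whenever $N'>N$ and
\[
K'\le e^{-2h}\Bigl(K-\frac{(N-2)(N'-2)}{N'-N}|\nabla h|^2-\Delta h\Bigr).
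\]

Take $\chi$ as in \eqref{eq:MN} with $x=p$ and $r=1/4$. Let $O$ be the component of $\{\chi>0\}$ containing $p$. Define $d'$ by multiplying the length element by $\chi^{-1}$, and put $\mm'=\chi^{-2}\mm$. Then (1) holds. Since $\log\chi$ is Lipschitz for $d'$, the $d'$-bounded sets are relatively compact in $O$, and $d'$ is complete.

Choose smooth convex $\Phi_j:[0,1]\to(0,1]$ with $0\le\Phi_j'\le1$ and $\Phi_j(s)=s$ for $s\ge1/j$. For $g_j=\Phi_j(\chi)$ and $h=-\log g_j$ we have
\[
e^{-2h}|\nabla h|^2=|\nabla g_j|^2\le C,\qquad-e^{-2h}\Delta h=g_j\Delta g_j-|\nabla g_j|^2\ge-C .
\]
So the time-changed spaces are $\RCD(-C/\delta,N+\delta)$. Each ball about $p$ in $(O,d',\mm')$ coincides with the corresponding ball in these spaces for large $j$. Hence (2) follows from the stability of the $\RCD$ condition \cite{GMS,EKS}.
\end{proof}

Countable unions of thin sets are thin. So by (1), if $S$ is closed and thin in $X$, then $S\cap O$ is closed and thin in $(O,d',\mm')$.

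\section{Proof of the main theorem}\label{sec:proof}

We prove Theorem \ref{thm:cover} in the first three subsections, and then deduce Theorem \ref{thm:main}.

\subsection{A quasilinear equation}

For parameters $0<\epsilon\le1\le M$ set
\[
a(s)=\epsilon+\Bigl(1+\frac{s^2}{M^2}\Bigr)^{-1/2},\qquad b(s)=(sa(s))'=\epsilon+\Bigl(1+\frac{s^2}{M^2}\Bigr)^{-3/2},\qquad A(\xi)=a(|\xi|)\xi .
\]
The map $A$ is the gradient of a convex function $F$ with $F(0)=0$. Its derivative has eigenvalues $b$ and $a$, and $\epsilon\le b\le a\le2$. Given a function $w$, we write $V=A(\nabla w)$ and $H=\Hess w$, and we evaluate $a$, $b$ and $q=a^2-\epsilon^2$ at $|\nabla w|$. Then
\begin{equation}\label{eq:flux}
|V|\le M+\epsilon|\nabla w|,\qquad0\le q|\nabla w|^2\le2M|V| .
\end{equation}
If $w\in D_\loc(\Delta,B)$, then $|\nabla w|\nabla a=(b-a)H\nu$, and therefore
\begin{equation}\label{eq:div}
\dv V=a\Delta w+(b-a)H(\nu,\nu),\qquad\epsilon|\Delta w|\le|\dv V|+\epsilon|H| .
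\end{equation}
Note that $b-a=0$ where $\nabla w=0$.

\begin{lemma}\label{lem:reilly}
Let $w\in D_\loc(\Delta,B)$, and let $\eta$ be a cutoff function supported in $B$. Then
\begin{align}
\int\eta b^2|H|^2&\le\int\eta\bigl((\dv V)^2+\kappa|V|^2\bigr)+a^2\la E_w,\nabla\eta\ra,\label{eq:R1}\\
\int\eta b^2|H|^2&\le\int\eta\bigl((\dv V)^2+\kappa|V|^2\bigr)+q\Hess\eta(\nabla w,\nabla w)+\la J,\nabla\eta\ra,\label{eq:R2}
\end{align}
where $J=2(\dv V)V-\epsilon^2(\Delta w\,\nabla w+H\nabla w)$. Moreover $|J|\le3(|\dv V|+b|H|)|V|$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:B} with $\phi=\eta a^2$, and add $\int\eta(b-a)^2H(\nu,\nu)^2$ to both sides. By \eqref{eq:div} this gives \eqref{eq:R1} with $b^2|H|^2$ replaced by
\[
Q=a^2|H|^2+2a(b-a)|H\nu|^2+(b-a)^2H(\nu,\nu)^2 .
\]
Let $H'$ be the component of $H\nu$ orthogonal to $\nu$, and let $H''$ be the restriction of the form $H$ to $\nu^\perp$. Then
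\[
Q=b^2H(\nu,\nu)^2+2ab|H'|^2+a^2|H''|^2\ge b^2|H|^2,
\]
which proves \eqref{eq:R1}.

For a test function $w$, integrating the divergence of $q\la\nabla w,\nabla\eta\ra\nabla w$ gives
\[
0=\int qH(\nabla w,\nabla\eta)+q\Hess\eta(\nabla w,\nabla w)+\bigl(q\Delta w+2a(b-a)H(\nu,\nu)\bigr)\la\nabla w,\nabla\eta\ra .
\]
By \eqref{eq:flux}, $q\nabla w\otimes\nabla w$ grows at most linearly in $\nabla w$. So every term is continuous in the graph norm, and the identity holds for $w\in D_\loc(\Delta,B)$. Adding it to \eqref{eq:R1} gives \eqref{eq:R2}. The bound for $J$ follows from \eqref{eq:div}, $\epsilon\le b$ and $\epsilon|\nabla w|\le|V|$.
\end{proof}

Take $\eta=\zeta^2$ and absorb the terms containing $H$ by Young's inequality. From \eqref{eq:R1} and \eqref{eq:div} we get
\begin{equation}\label{eq:cacc}
\int\zeta^2\bigl(|H|^2+(\Delta w)^2\bigr)\le C(\epsilon,K)\int\zeta^2(\dv V)^2+(\zeta^2+|\nabla\zeta|^2)|\nabla w|^2 .
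\end{equation}
From \eqref{eq:R2} and \eqref{eq:flux} we get
\begin{equation}\label{eq:key}
\int\zeta^2b^2|H|^2\le C(K)\int\zeta^2\bigl((\dv V)^2+|V|^2\bigr)+|V|^2|\nabla\zeta|^2+M|V|\,|\Hess(\zeta^2)| .
\end{equation}
The constant in \eqref{eq:key} is independent of $\epsilon$ and $M$.

Regularity results of the following kind were proved by a Galerkin method in \cite{SV}. We include the short argument needed in our case.

\begin{lemma}\label{lem:reg}
If $w\in W^{1,2}_\loc(B)$ and $\dv A(\nabla w)\in L^2_\loc(B)$, then $w\in D_\loc(\Delta,B)$.
\end{lemma}

\begin{proof}
The operator $Pw=w-\dv A(\nabla w)$ from $W^{1,2}(X)$ to its dual is Lipschitz and strongly monotone. Hence it is a bi-Lipschitz bijection.

We first show that $Pw=g\in L^2(X)$ implies $w\in D(\Delta)$. For any $z\in D(\Delta)$, apply \eqref{eq:B} with $\phi=a(|\nabla z|)-\epsilon\le1$. Since $a-\epsilon\ge a-b\ge0$, we have $(a-\epsilon)|H|^2+(b-a)|H\nu|^2\ge0$. Together with \eqref{eq:div} this yields
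\begin{equation}\label{eq:coerc}
\int\dv A(\nabla z)\,\Delta z\ge\epsilon\|\Delta z\|^2-\kappa\|\nabla z\|^2 .
\end{equation}
Let $W_k$ be the spectral subspace of $-\Delta$ for $[0,k]$. Let $z_k\in W_k$ solve $Pz_k=g$ when tested against elements of $W_k$. By strong monotonicity $z_k\to w$ in $W^{1,2}$. Testing against $\Delta z_k\in W_k$ and using \eqref{eq:coerc} bounds $\|\Delta z_k\|$. Thus $w\in D(\Delta)$.

In the general case, after cutting off $w$ and shrinking $B$, we may assume that $w\in W^{1,2}(X)$ and that $Pw$ is given by an $L^2$ function on $B$. Let $\chi$ be a cutoff function supported in $B$ and equal to $1$ on an open set $B'$. Choose $g_k\in L^2(X)$ converging to $Pw$ in the dual of $W^{1,2}$, and solve
\[
Pw_k=\chi Pw+(1-\chi)g_k .
\]
Then $w_k\in D(\Delta)$, $w_k\to w$ in $W^{1,2}$, and $\dv A(\nabla w_k)$ is bounded in $L^2(B')$. By \eqref{eq:cacc}, $\Delta w_k$ is bounded in $L^2_\loc(B')$, and the lemma follows.
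\end{proof}

\subsection{The Hessian estimate on the covering space}

Let $\pi:\tU\to U=X\setminus S$ be as in Theorem \ref{thm:cover}, and let $\tilde\mm$ be the lifted measure. Small balls of $\tU$ are isomorphic to balls of $X$, so the local calculus applies on $\tU$. Being a connected, locally compact metric space, $\tU$ is separable. Hence the fibres of $\pi$ are countable. Let $W^{1,2}(\tU)$ be the Hilbert space of $u\in W^{1,2}_\loc(\tU)$ with $u,|\nabla u|\in L^2$. We identify functions on $U$ with their lifts.

\begin{lemma}\label{lem:dense}
$\Lip_c(\tU)$ is dense in $W^{1,2}(\tU)$.
\end{lemma}

\begin{proof}
Given $u$, put $\rho(x)=(\sum_{\pi(y)=x}u(y)^2)^{1/2}$. Then $\rho\in W^{1,2}(U)$ and $|\nabla\rho|^2(x)\le\sum_{\pi(y)=x}|\nabla u|^2(y)$. It follows that $u\min\{1,L/\rho\}\to u$ in $W^{1,2}(\tU)$ as $L\to\infty$. So we may assume $\rho\le L$.

We have $\chi_Ru\to u$ as $R\to\infty$. With $\zeta_k$ from Lemma \ref{lem:cutoff} we also have $\zeta_ku\to\chi_Ru$, because
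\[
\int_{\tU}u^2|\nabla(\zeta_k-\chi_R)|^2\le L^2\int_X|\nabla(\zeta_k-\chi_R)|^2 .
\]
By a partition of unity we may now assume that $u$ is supported over a compact subset of an evenly covered ball. Discard all but finitely many sheets, and approximate by Lipschitz functions on each remaining sheet.
\end{proof}

Let $\Delta$ also denote the self-adjoint Laplacian of the Dirichlet form $\int|\nabla u|^2$ on $W^{1,2}(\tU)$, and let $D(\Delta,\tU)$ be its domain. By Bishop--Gromov there is $\gamma>0$ with $\mm(B_R(o))\le Ce^{\gamma R}$ for all $R$. Put $\lambda=4\gamma^2+1$. Fix a smooth even function $\psi:\R\to[0,1]$ equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$.

\begin{proposition}\label{prop:hess}
Every $u\in D(\Delta,\tU)$ satisfies $\|\Hess u\|\le C(K,N)\|\lambda u-\Delta u\|$.
\end{proposition}

\begin{proof}
Put $f=\lambda u-\Delta u$. By approximation, interior estimates and Fatou's lemma, we may assume that $f$ is bounded and has compact support in $\tU$. Constants $C_f$ may depend on $f$ and on the spaces, but not on $\epsilon$, $M$ or $R$.

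\smallskip
\textbf{Step 1. Random signs.} Let
\[
\mathcal L=\bigl\{(x,\sigma)\ :\ x\in U,\ \sigma:\pi^{-1}(x)\to\{\pm1\}\bigr\}.
\]
Over an evenly covered ball $B\Subset U$, a labelling of the sheets identifies $\mathcal L$ with $B\times\Omega$. Here $\Omega$ is a countable product of copies of $\{\pm1\}$, with the uniform product probability measure $\mathbb P$. Two labellings differ by a locally constant permutation, and permutations preserve $\mathbb P$. So the measure $\mm\otimes\mathbb P$ is well defined on $\mathcal L$, as are derivatives in the variable $x$. A function on $U$ has the same integral over $\mathcal L$ as over $U$.

Let $\mathbb W$ be the Hilbert space of functions $w$ on $\mathcal L$ which lie in $L^2(\Omega;W^{1,2}(B))$ in every such chart and have $w,|\nabla w|\in L^2(\mathcal L)$. By truncation and Lemma \ref{lem:cutoff}, the functions supported over compact subsets of $U$ are dense in $\mathbb W$.

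For $g\in L^2(\tU)$ define
\[
g^\sharp(x,\sigma)=\sum_{\pi(y)=x}\sigma(y)g(y).
\]
The signs are orthonormal in $L^2(\Omega)$. So the series converges in $L^2(\mathcal L)$, and $\sharp$ preserves the $L^2$ norms of a function, of its gradient and of its Hessian. Thus $u^\sharp\in\mathbb W$, and $\lambda u^\sharp-\Delta u^\sharp=f^\sharp$ in every chart. By density this equation can be tested against all of $\mathbb W$. The function $f^\sharp$ is bounded and supported over a compact set. It remains to bound $\|\Hess u^\sharp\|$. All integrals in the rest of this proof are over $\mathcal L$.

\smallskip
\textbf{Step 2. The approximate solutions.} Let $w\in\mathbb W$ minimize the strictly convex coercive functional $\int F(\nabla w)+\frac\lambda2w^2-f^\sharp w$. With $V=A(\nabla w)$ we have
\begin{equation}\label{eq:EL}
\int\la V,\nabla\phi\ra+\lambda w\phi=\int f^\sharp\phi\qquad\text{for all }\phi\in\mathbb W .
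\end{equation}
Testing with $(\pm w-\lambda^{-1}\sup|f^\sharp|)_+$ gives $|w|\le C_f$. In the same way $|u^\sharp|\le C_f$. Testing with $w$ gives $\lambda\|w\|\le\|f\|$ and $\int a|\nabla w|^2\le\|f\|^2$. Since $\dv V=\lambda w-f^\sharp$, we obtain
\begin{equation}\label{eq:energy}
\|\dv V\|\le2\|f\|,\qquad\|V\|^2\le2\|f\|^2,\qquad\|\epsilon\nabla w\|^2\le\epsilon\|f\|^2 .
\end{equation}
Next test with $e^{2h}w$, where $h=\gamma\min\{d(o,\cdot),R\}$. We have $2\gamma a|w||\nabla w|\le\frac12a|\nabla w|^2+4\gamma^2w^2$, so the choice of $\lambda$ gives $\int e^{2h}a|\nabla w|^2\le\int e^{2h}(f^\sharp)^2$. Hence
\begin{equation}\label{eq:decay}
\int_{\{d(o,\cdot)\ge R\}}|V|^2\le C_fe^{-2\gamma R}.
\end{equation}
By \eqref{eq:chiR} and \eqref{eq:CZ}, $\Hess(\chi_R^2)$ vanishes on $B_R(o)$ and has $L^2$ norm at most $Ce^{\gamma R/2}$. Therefore
\begin{equation}\label{eq:far}
\int|V|\,|\Hess(\chi_R^2)|\le C_fe^{-\gamma R/2}.
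\end{equation}

In each chart, $w(\cdot,\sigma)$ solves $\dv V=\lambda w-f^\sharp$ for almost every $\sigma$. By Lemma \ref{lem:reg} it belongs to $D_\loc(\Delta,B)$. Integrating \eqref{eq:cacc} in $\sigma$ shows that $\Hess w$ and $\Delta w$ are square integrable over compact subsets of $U$. Inequality \eqref{eq:R2} is linear in $\eta$. By a partition of unity and integration in $\sigma$, it holds on $\mathcal L$ for every cutoff function $\eta$ supported in $U$. Consequently so does \eqref{eq:key}.

\smallskip
\textbf{Step 3. Choice of parameters.} Let $U_1\Subset U_2\Subset\cdots$ be open sets exhausting $U$. For each $j$ we take $M=j$, and then choose $R$, $\zeta_j$ and $\epsilon$ in this order.

Choose $R$ so that $U_j\subset B_R(o)$ and the right side of \eqref{eq:far} is at most $j^{-2}$. By Lemma \ref{lem:cutoff} there is a cutoff function $\zeta_j$, supported in $U$ and equal to $1$ on $U_j$, with
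\[
M^2\int|\nabla(\zeta_j-\chi_R)|^2+|\Hess(\zeta_j^2-\chi_R^2)|\le\frac1j .
\]
Here $\nabla(\zeta_j-\chi_R)\in L^\infty$ and $\Hess(\zeta_j^2-\chi_R^2)\in L^2$. By \eqref{eq:flux} and the last bound in \eqref{eq:energy}, we can choose $\epsilon\le1/j$ so small that
\[
\int|V|^2|\nabla(\zeta_j-\chi_R)|^2+M|V|\,|\Hess(\zeta_j^2-\chi_R^2)|\le\frac3j .
\]
Denote the resulting objects by $w_j,V_j,A_j,b_j$. Inserting these bounds, \eqref{eq:chiR} and \eqref{eq:energy} into \eqref{eq:key} gives
\begin{equation}\label{eq:uniform}
\int\zeta_j^2b_j^2|\Hess w_j|^2\le C(K,N)\Bigl(\|f\|^2+\frac1j\Bigr).
\end{equation}

\smallskip
\textbf{Step 4. Convergence of the gradients.} The functions $e_j=w_j-u^\sharp$ are bounded in $L^2\cap L^\infty$. Put $D_j=\la V_j-A_j(\nabla u^\sharp),\nabla e_j\ra\ge0$. Let $\zeta$ be a fixed cutoff function supported in $U$. Test \eqref{eq:EL} and the equation of $u^\sharp$ with $\zeta e_j$, and subtract. This gives
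\begin{equation}\label{eq:Dj}
\int\zeta D_j\le\int\zeta\,|A_j(\nabla u^\sharp)-\nabla u^\sharp|\,|\nabla e_j|+\int|e_j|\,|V_j-\nabla u^\sharp|\,|\nabla\zeta| .
\end{equation}

Since $u^\sharp$ and $\Delta u^\sharp$ are bounded, $\nabla u^\sharp$ is bounded over $\supp\zeta$. So $A_j(\nabla u^\sharp)\to\nabla u^\sharp$ uniformly there. Since $a(s)s^2\ge s-1$, the gradients $\nabla w_j$ are bounded in $L^1$ over $\supp\zeta$. Hence the first term on the right of \eqref{eq:Dj} tends to zero. For any $R$, the second term is at most
\[
C_f\Bigl(\int_{\{d(o,\cdot)\ge R\}}|V_j-\nabla u^\sharp|^2\Bigr)^{1/2}+C_f\|\nabla(\zeta-\chi_R)\| .
\]
By \eqref{eq:decay} and Lemma \ref{lem:cutoff}, we can make this arbitrarily small, uniformly in $j$, with $\zeta=1$ on any given compact subset of $U$. Thus $D_j\to0$ in $L^1$ over compact subsets of $U$.

The derivative of $A_j$ at $\xi$ is at least $(1+|\xi|^2)^{-3/2}$. Hence $D_j\ge c(L)\min\{|\nabla e_j|^2,|\nabla e_j|\}$ wherever $|\nabla u^\sharp|\le L$. We conclude that $\nabla w_j\to\nabla u^\sharp$ in measure over compact subsets of $U$.

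\smallskip
\textbf{Step 5. Passing to the limit.} Fix $L$. The uniformly bounded fields $W_j=\psi(|\nabla w_j|/L)\nabla w_j$ converge to $W=\psi(|\nabla u^\sharp|/L)\nabla u^\sharp$ in $L^2$ over compact subsets of $U$. For $j\ge2L$ we have $b_j\ge2^{-3/2}$ on $\{|\nabla w_j|\le2L\}$. So $|\nabla W_j|\le Cb_j|\Hess w_j|$ with an absolute constant $C$.

The covariant derivative is closed, hence weakly closed, and the same is true after integration in $\sigma$. By \eqref{eq:uniform}, $\nabla W_j$ converges weakly to $\nabla W$ over compact subsets of $U$, and $\|\nabla W\|\le C(K,N)\|f\|$. Finally $\nabla W=\Hess u^\sharp$ on $\{|\nabla u^\sharp|<L\}$. Letting $L\to\infty$ completes the proof.
\end{proof}

\subsection{The completed covering space}

We do not yet know that balls in $\tU$ have finite measure. We prove this by a gradient estimate involving the Gaussian isoperimetric profile, in the spirit of Bakry--Ledoux \cite{BL}.

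\begin{lemma}\label{lem:growth}
For $y\in\tU$ there is $C$ such that $\tilde\mm(B_r(y))\le Ce^{Cr^2}$ for all $r>0$.
\end{lemma}

\begin{proof}
Choose a nonzero $f\in\Lip_c(\tU)$ with $0\le f\le\lambda/4$, and let $u=(\lambda-\Delta)^{-1}f$. Then $u$ is locally Lipschitz and $0<u\le1/4$. By Proposition \ref{prop:hess}, $s=|\nabla u|$ belongs to $W^{1,2}(\tU)$.

Let $0\le\eta\in\Lip_c(\tU)$ and $s_\tau=(s^2+\tau^2)^{1/2}$. Apply \eqref{eq:B} with $\phi=\eta/s_\tau$, and integrate the terms containing $\Delta u$ by parts. Since $|\Hess u(\nabla u)|\le s_\tau|\Hess u|$, we get $\int\la\nabla s_\tau,\nabla\eta\ra\le\int\eta(\kappa s+|\nabla\Delta u|)$. Letting $\tau\to0$ gives
\begin{equation}\label{eq:kato}
\int\la\nabla s,\nabla\eta\ra\le\int\eta\bigl((\kappa+\lambda)s+|\nabla f|\bigr).
\end{equation}

Let $\Phi$ be the standard Gaussian distribution function and $I=\Phi'\circ\Phi^{-1}$. On $(0,1/2]$ we have $II''=-1$ and $0\le xI'(x)\le I(x)$. Choose $\Lambda$ so large that
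\[
\Lambda^2\ge\kappa+2\lambda+2,\qquad|\nabla f|\le\Lambda I(u).
\]
This is possible because $u$ has a positive lower bound on $\supp f$. For $0<\delta<1/4$ put $\Theta=\Lambda I(u+\delta)$. Then $|\nabla\Theta|\in L^2$, and by the chain rule
\begin{equation}\label{eq:barrier}
\int\la\nabla\Theta,\nabla\eta\ra\ge\int\eta\Bigl(\frac{\Lambda^2s^2}\Theta-\lambda\Lambda uI'(u+\delta)\Bigr).
\end{equation}
By Lemma \ref{lem:dense} and Fatou's lemma, \eqref{eq:kato} and \eqref{eq:barrier} hold for all $0\le\eta\in W^{1,2}(\tU)$. Take $\eta=(s-\Theta)_+$ and subtract. Where $\eta>0$, both $|\nabla f|$ and $\Lambda uI'(u+\delta)$ are at most $\Theta<s$. Hence
\[
\int|\nabla\eta|^2\le(\kappa+2\lambda+1-\Lambda^2)\int\eta s\le-\int\eta s ,
\]
so $\eta=0$. Letting $\delta\to0$ gives $|\nabla u|\le\Lambda I(u)$. Thus $\Phi^{-1}\circ u$ is $\Lambda$-Lipschitz, and $u\ge ce^{-Cr^2}$ on $B_r(y)$. The lemma follows since $u\in L^2$.
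\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
The space $Y$ is a complete separable length space, and $\tU$ is an open dense subset of full measure. We check the conditions of Theorem \ref{thm:char}. Condition (a) is Lemma \ref{lem:growth}. By locality of weak gradients, restriction embeds $W^{1,2}(Y)$ isometrically in $W^{1,2}(\tU)$. The image is closed and contains $\Lip_c(\tU)$. By Lemma \ref{lem:dense} the two spaces coincide, which gives (b). A function with $|\nabla u|\le1$ is locally $1$-Lipschitz on the length space $\tU$. It is therefore $1$-Lipschitz and extends to $Y$, which gives (c).

Let $u,\phi$ be as in (d), and put $\psi_L=\psi(|\nabla u|/L)$. For $0\le\eta\in\Lip_c(\tU)$, the dimensional version of \eqref{eq:B} and a partition of unity give
\[
\int\eta\psi_L\Bigl(\frac{(\Delta u)^2}N+K|\nabla u|^2\Bigr)\le\int\eta\psi_L(\Delta u)^2+\la E_u,\nabla(\eta\psi_L)\ra .
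\]
By Proposition \ref{prop:hess}, $\psi_LE_u\in L^2$ and
\[
|\nabla u||\nabla\psi_L|\le C\,\mathbf 1_{\{|\nabla u|\ge L\}}|\Hess u|\in L^2 .
\]
So by Lemma \ref{lem:dense} and truncation we may take $\eta=\phi$. The field $\phi\psi_L\nabla u$ and its divergence lie in $L^2$. Using Lemma \ref{lem:dense} again,
\[
\int\phi\psi_L(\Delta u)^2+\Delta u\la\nabla u,\nabla(\phi\psi_L)\ra=-\int\phi\psi_L\la\nabla u,\nabla\Delta u\ra .
\]
Also $\psi_L\Hess u(\nabla u)$ is the gradient of $\Psi_L=\int_0^{|\nabla u|}r\psi(r/L)\,dr\in W^{1,2}(\tU)$. Therefore
\[
\int\phi\psi_L\Bigl(\frac{(\Delta u)^2}N+\la\nabla u,\nabla\Delta u\ra+K|\nabla u|^2\Bigr)\le\int\Psi_L\Delta\phi+C\int_{\{|\nabla u|\ge L\}}\phi|\Hess u|^2 .
\]
As $L\to\infty$, dominated convergence gives (d).
\end{proof}

\subsection{Closed sets}

\begin{proposition}\label{prop:closed}
Theorem \ref{thm:main} holds when $S$ is closed, even with $B_1(p)$ replaced by $B_{1/2}(p)$.
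\end{proposition}

\begin{proof}
Take $(O,d',\mm')$ from Lemma \ref{lem:local}. Let $\tU$ be the universal cover of $O\setminus S$, and let $Y$ be its completion. By Theorem \ref{thm:cover}, $Y$ is $\RCD(-C/\delta,n+\delta)$ for every $\delta\in(0,1]$.

Let $t\le1/4$, and fix $x\in B_t(p)\setminus S$ with a lift $\tilde x$. For $R\le1$, the Bishop--Gromov inequality with $\delta=R$ gives
\[
\frac{\tilde\mm(B_R(\tilde x))}{\tilde\mm(B_{R/2}(\tilde x))}\le2^{n+\delta}e^{CR^2/\delta}\le2^ne^{C(n)R}.
\]
The density of $Y$ at $\tilde x$ is $\theta(x)\le1$. Multiplying over the radii $2^{-i}R$, we obtain
\begin{equation}\label{eq:bishop}
\tilde\mm(B_R(\tilde x))\le e^{C(n)R}\omega_nR^n\qquad(0<R\le1).
\end{equation}

Let $G$ be the image of $\pi_1(B_t(p)\setminus S,x)$ in $\pi_1(O\setminus S,x)$. It acts freely and isometrically on $\tU$. Since $O\subset B_{1/2}(p)$, it suffices to bound $|G|$. By Theorem \ref{thm:wang}, each loop in $B_t(p)\setminus S$ is homotopic there to a chain of paths of length less than $t$. Apply Lemma \ref{lem:paths} to broken geodesics through $p$. It shows that each vertex of the chain is joined to $x$ in $B_t(p)\setminus S$ by a path of length less than $2t$. Hence
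\begin{equation}\label{eq:gen}
G\text{ is generated by elements that move }\tilde x\text{ by less than }5t .
\end{equation}

Suppose $|G|>k$ for an integer $k\ge1$. Balls in the word metric grow strictly until they exhaust the group. So there are distinct $g_0,\dots,g_k\in G$ moving $\tilde x$ by less than $5kt$. Let $t\le r\le1/4$ and $R=r+(5k+1)t$. By Lemma \ref{lem:paths}, every $y\in B_r(p)\setminus S$ has a lift $\tilde y\in B_{r+t}(\tilde x)$. Then $g_0\tilde y,\dots,g_k\tilde y$ are distinct lifts of $y$ in $B_R(\tilde x)$. Thus $(k+1)\HH^n(B_r(p))\le\tilde\mm(B_R(\tilde x))$. If $R\le1$, then \eqref{eq:nc} and \eqref{eq:bishop} give
\begin{equation}\label{eq:count}
(k+1)v\le e^{C(n)R}\Bigl(1+\frac{(5k+1)t}r\Bigr)^n .
\end{equation}

For $k=\lfloor1/v\rfloor$ the left side exceeds $1$. Choosing first $r$ and then $t$ small in terms of $n$ and $v$ contradicts \eqref{eq:count}. So $|G|\le1/v$. For $k=\lfloor2/v\rfloor$ the left side exceeds $2$, and $5k+1\le11/v$. In this case $r=r(n)$ and $t=c(n)v$ give a contradiction.
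\end{proof}

\subsection{Countable unions of closed sets}

In this subsection $(X,d,\HH^n)$ is an $\RCD(K,n)$ space, and $S$ is an $F_\sigma$ set with $\HH^{n-2}(S)=0$. A subset of an open set $O$ is \emph{admissible} if it is contained in $S$ and is relatively closed in $O$. Let $D$ be the closed disc, and put $\delta_O=\min\{1,d(\cdot,X\setminus O)\}$, with $\delta_X=1$.

\begin{lemma}\label{lem:push}
Let $O$ be open and $0<c\le1/2$. There is an admissible set $T\subset O$ with the following property. Let $T'\supset T$ be admissible, and let $f:D\to O\setminus T$ be continuous with $f(\partial D)\cap S=\emptyset$. Then there is a continuous $f':D\to O\setminus T'$ such that $f'=f$ on $\partial D$ and $d(f,f')\le c\,\delta_O\circ f$.
\end{lemma}

\begin{proof}
For $x\in O$ let $B_x$ be the ball about $x$ of radius $c\,\delta_O(x)/4$. By Proposition \ref{prop:closed} and rescaling, there is a smaller concentric ball $B_x'$ such that the groups
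\[
G_x(T)=\im\bigl(\pi_1(B_x'\setminus T)\to\pi_1(B_x\setminus T)\bigr)
\]
have order bounded independently of the admissible set $T$. We use a fixed base point outside $S$. For $T\subset T'$ the natural map $G_x(T')\to G_x(T)$ is onto, by Lemma \ref{lem:paths} and Theorem \ref{thm:wang}.

Choose an admissible $T_x\subset\overline B_x$ for which $|G_x(T_x)|$ is maximal. For every admissible $T'\supset T_x$, the map $G_x(T')\to G_x(T_x)$ is then an isomorphism. In other words,
\begin{equation}\label{eq:stable}
\text{a loop in }B_x'\setminus T'\text{ that contracts in }B_x\setminus T_x\text{ also contracts in }B_x\setminus T' .
\end{equation}
Using a compact exhaustion of $O$, choose points $x_i$ with no accumulation point in $O$ such that the balls $B_{x_i}'$ cover $O$. By the choice of radii, the family $\{\overline B_{x_i}\}$ is locally finite in $O$. Hence $T=\bigcup_iT_{x_i}$ is admissible.

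Let $T'$ and $f$ be given. By Theorem \ref{thm:wang}, each point of $O\setminus T$ lies in an open ball $B''\subset B_{x_i}'\setminus T$, for some $i$, all of whose loops contract in $B_{x_i}\setminus T$. Triangulate $D$ so that $f$ maps each triangle into such a ball. By Lemma \ref{lem:paths} we can move the interior vertices and edges off $T'$, so slightly that the boundary of each triangle stays in its ball $B''$. By \eqref{eq:stable} this boundary bounds a disc in $B_{x_i}\setminus T'$. These discs define $f'$. On each triangle, $f$ and $f'$ take values in the same $B_{x_i}$, whose diameter is at most $c\,\delta_O(y)$ for every $y\in B_{x_i}$.
\end{proof}

\begin{proposition}\label{prop:Fsigma}
Every connected open set $O$ has an admissible subset $T$ such that $\pi_1(O\setminus S)\to\pi_1(O\setminus T)$ is injective.
\end{proposition}

\begin{proof}
Write $S=\bigcup_{j\ge1}S_j$ with $S_j$ closed, and put $O_1=O$. Given $O_j$, let $T_j\subset O_j$ be the set from Lemma \ref{lem:push} with $c=2^{-j}$. Enlarging it preserves its property, so we may assume $T_j\supset S_j\cap O_j$. Put $O_{j+1}=O_j\setminus T_j$. Then $\bigcap_jO_j=O\setminus S$. We claim that $T=T_1$ works.

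Suppose a loop in $O\setminus S$ bounds a disc $f_1:D\to O_2$. Given $f_j:D\to O_{j+1}$, apply Lemma \ref{lem:push} in $O_j$ with $T'=O_j\setminus O_{j+2}$. We get $f_{j+1}:D\to O_{j+2}$ with the same boundary values and
\[
d(f_j,f_{j+1})\le2^{-j}\,\delta_{O_j}\circ f_j .
\]
The maps $f_j$ converge uniformly to a map $f$. Fix $i$. The function $\delta_{O_i}$ is $1$-Lipschitz, and $\delta_{O_j}\le\delta_{O_i}$ for $j\ge i$. Hence
\[
\delta_{O_i}\circ f\ge\prod_{j\ge i}(1-2^{-j})\cdot\delta_{O_i}\circ f_i>0 .
\]
So $f(D)\subset O_i$ for every $i$, and $f$ contracts the loop in $O\setminus S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:Fsigma} with $O=B_1(p)$. The group in the theorem embeds in $\im(\pi_1(B_t(p)\setminus T)\to\pi_1(B_1(p)\setminus T))$. The order of this group is bounded by Proposition \ref{prop:closed}, applied to the closed set $T\cap\overline B_{1/2}(p)$.
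\end{proof}

\section{Applications}\label{sec:app}

\begin{proof}[Proof of Corollary \ref{cor:reg}]
The set $\mathcal S^{n-3}=X\setminus\mathcal R^+$ is empty if $n=2$. Otherwise it has Hausdorff dimension at most $n-3$ \cite{CC,DPG}. Let $e(x,r)$ be the pointed Gromov--Hausdorff distance from $(X,d/r,x)$ to the class of proper spaces that split off $\R^{n-2}$. It is continuous in $x$, and by Gromov's compactness theorem
\[
\mathcal S^{n-3}=\bigcup_{j\ge1}\ \bigcap_{0<r\le1/j}\{x:e(x,r)\ge1/j\}.
\]
So $\mathcal S^{n-3}$ is an $F_\sigma$ set, and Theorem \ref{thm:main} gives the first statement.

Up to change of base point, the groups in question decrease as $t$ decreases. Being finite, they stabilize. Choose $v'<\theta(p)$ with $\lfloor1/v'\rfloor=\lfloor1/\theta(p)\rfloor$. For small $r$ we have $(X,d/r,p)\in\mathcal N(n,v')$. Applying Theorem \ref{thm:main} to this space bounds the stable order by $\lfloor1/v'\rfloor\le1/\theta(p)$.
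\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:kahler}]
We use the complex analytic $\epsilon$-regularity theorem of Liu--Sz\'ekelyhidi \cite[Proposition 3.2]{LS}. It implies that a point of $Z$ at which some tangent cone splits off $\R^{2n-2}$ belongs to $\mathscr R$. Thus the closed set $Z\setminus\mathscr R$ lies in $\mathcal S^{2n-3}$ and has zero $\HH^{2n-2}$ measure. Part (1) follows from Theorem \ref{thm:main}.

For (2), recall how the Ricci form is defined in \cite[Section 4]{LS}. Near a point of $\mathscr R$, holomorphic charts on the approximating manifolds converge to a chart of $Z$. Write their volume forms as $e^{-h_i}d\mathscr L$, where $\mathscr L$ is Lebesgue measure in the chart. Along a subsequence $h_i\to h$ in $L^1_\loc$, and $\Ric=\sqrt{-1}\partial\bar\partial h$. The measures $e^{-h}d\mathscr L$ patch together on $\mathscr R$. Fatou's lemma and volume convergence give
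\begin{equation}\label{eq:fatou}
e^{-h}d\mathscr L\le d\HH^{2n}.
\end{equation}

Suppose $\Ric=\sqrt{-1}\partial\bar\partial\varphi$ on $B_r(x)\cap\mathscr R$, with $\varphi$ as in the definition of exactness. After shrinking $r$, the function $\varphi$ is bounded above. In each chart $h-\varphi$ agrees almost everywhere with a pluriharmonic function. So the volume form $e^{\varphi-h}d\mathscr L$ defines a smooth flat Hermitian metric on the canonical bundle of $B_r(x)\cap\mathscr R$.

By Theorem \ref{thm:main}, rescaled at $x$, the holonomy of this metric over a smaller set $B_{r'}(x)\cap\mathscr R$ is finite. Hence for some $m\ge1$ the bundle $K_{\mathscr R}^{\otimes m}$ has a parallel unit section $\Omega$ there. It is holomorphic and nowhere zero, so the normal space $Z$ is $\mathbb Q$-Gorenstein near $x$. By \eqref{eq:fatou},
\[
\int_{B_{r'}(x)\cap\mathscr R}|\Omega\wedge\bar\Omega|^{1/m}\le C\int_{B_{r'}(x)\cap\mathscr R}e^\varphi\,d\HH^{2n}<\infty .
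\]
This is the criterion for log terminal singularities in \cite[Lemma 6.4]{EGZ}.
\end{proof}

The passage from finite holonomy to log terminal singularities is the one used for Ricci-flat cones in \cite[Corollary 1.3]{SWZ}.

\begin{proof}[Proof of Corollary \ref{cor:global}]
By Proposition \ref{prop:Fsigma} with $O=X$, we may assume that $S$ is closed. By Theorem \ref{thm:cover}, the completed universal cover $Y$ of $X\setminus S$ is an $\RCD(n-1,n)$ space. Its density at a point of $\tU$ is at most $1$. The Bonnet--Myers and Bishop--Gromov theorems give
\[
|\pi_1(X\setminus S)|\,\HH^n(X)=\tilde\mm(Y)\le\HH^n(\mathbb S^n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:margulis}]
Define $Y$, $\tilde x$ and $G$ as in the proof of Proposition \ref{prop:closed}. Neither this construction nor \eqref{eq:gen} uses non-collapsing. The space $Y$ is $\RCD(-C(N),N+1)$. So it is proper, and every ball of radius $4$ in it is covered by $k(N)$ balls of radius $1$. The orbit of $\tilde x$ is free and uniformly separated, so $G$ acts properly discontinuously on $Y$.

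By the Margulis lemma of Breuillard--Green--Tao \cite[Corollary 11.17]{BGT}, there is $\epsilon>0$, depending only on $k(N)$, such that the elements moving $\tilde x$ by less than $\epsilon$ generate a virtually nilpotent group. If $5t\le\epsilon$, this group is $G$ by \eqref{eq:gen}. The group in the corollary is a quotient of $G$.
\end{proof}

\section{Discussion}\label{sec:disc}

In Corollary \ref{cor:reg} one cannot replace $\mathcal R^+$ by $\mathcal R$. Indeed, the regular set of a two-dimensional cone of angle less than $2\pi$ has fundamental group $\mathbb Z$. On the other hand, $X\setminus\mathcal R=\{\theta<1\}$ is an $F_\sigma$ set, since $\theta$ is lower semicontinuous. So Theorem \ref{thm:main} applies to $\mathcal R$ itself whenever $\HH^{n-2}(X\setminus\mathcal R)=0$, even if $\mathcal R$ is not open.

The $F_\sigma$ hypothesis holds for all the usual singular strata. Our proof uses it to remove closed sets one at a time.

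\begin{question}
Does Theorem \ref{thm:main} hold for an arbitrary set $S$ with $\HH^{n-2}(S)=0$?
\end{question}

In the collapsed case, the result we quote from \cite{BGT} gives no bound on the index of the nilpotent subgroup.

\begin{question}
Does the group in Corollary \ref{cor:margulis} contain a nilpotent subgroup whose index is bounded in terms of $N$ alone?
\end{question}

\end{document}
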